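\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Step}{Step}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\newcommand{\ka}{\mathfrak a}
\newcommand{\kb}{\mathfrak b}
\newcommand{\kc}{\mathfrak c}
\newcommand{\kg}{\mathfrak g}
\newcommand{\km}{\mathfrak m}
\newcommand{\kp}{\mathfrak p}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\Spec}{Spec}
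\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{A Tsen theorem for Stein spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a system of homogeneous equations over the field of meromorphic functions on a Stein space has a nontrivial solution as soon as it has enough variables. The number of variables needed depends only on the degrees of the equations and on the dimension of the space. We deduce a period-index bound for these fields, in all dimensions and for all periods.
\end{abstract}

\maketitle

\section*{Introduction}

By the theorem of Tsen and Lang \cite{Lang}, a form of degree $d$ in more than $d^n$ variables over the function field of a complex variety of dimension $n$ has a nontrivial zero. This is the source of the known bounds on quadratic forms and on division algebras over function fields of arbitrary dimension.

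Let $S$ be an irreducible reduced Stein space of dimension $n$, for instance $\C^n$, and let $\cM(S)$ be its field of meromorphic functions. Tsen's proof counts the coefficients of polynomials of bounded degree, and there is nothing to count in $\cM(S)$. Benoist \cite{Surface} has determined the cohomological dimension, the $u$-invariant and the period-index relation of $\cM(S)$ when $n=2$, by comparing its Galois cohomology with singular cohomology. In higher dimensions, such comparison theorems are available for Stein compacta \cite{Compacta} and for the ring $\cO(S)$ \cite{Algebras}, but not for the field $\cM(S)$.

In this article, we solve equations over $\cM(S)$ directly, with no restriction on $n$.

\subsection{Forms in many variables}

Here is our main result.

\begin{thm}[Theorem \ref{thmain}]\label{intromain}
For all $n,d,r\geq 1$, there is an integer $N$ with the following property. If $S$ is an irreducible reduced Stein space of dimension $\leq n$, then any $r$ forms of positive degrees $\leq d$ in $N$ variables over $\cM(S)$ have a nontrivial common zero in $\cM(S)^N$.
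\end{thm}

For example, a homogeneous equation whose coefficients are entire functions on $\C^n$ has a nonzero entire solution if it has enough unknowns. No hypothesis is made on the singularities of $S$ or of the equations, or on the growth of the coefficients. The theorem extends to finitely generated extensions of $\cM(S)$ (Corollary \ref{corfg}).

The closest earlier results that we know of concern dimension $2$: quadratic forms on Stein surfaces \cite{Surface}, and diagonal forms over $\C((x,y))$ \cite{CDLR}.

\subsection{The period-index problem}

The period $\per(\eta)$ of a Brauer class $\eta$ is its order, and its index $\ind(\eta)$ is the degree of the division algebra that represents it. Over $\cM(S)$, they are equal if $n\leq 2$ \cite{Surface}. Benoist and Hotchkiss \cite{BH} showed that they may differ in general, and ask whether $\ind(\eta)\mid\per(\eta)^{n-1}$. We obtain a bound of this shape.

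\begin{thm}[Theorem \ref{thpi}]\label{intropi}
For all $n\geq 1$ and all primes $p$, there is an integer $e$ such that $\ind(\eta)\mid\per(\eta)^e$ for all irreducible reduced Stein spaces $S$ of dimension $\leq n$ and all $p$-primary classes $\eta\in\Br(\cM(S))$.
\end{thm}

We also bound the number of cyclic algebras needed to represent a class of given period. These are the Stein counterparts of Matzri's results \cite{Matzri} on function fields, in which the exponent depends on $p$ as well.

\subsection{The size of the bounds}

Our integer $N$ is far larger than the value $rd^n+1$ suggested by the algebraic case, and we do not prove that $\cM(S)$ is a $C_i$ field for any $i$. Likewise, Theorem \ref{intromain} bounds the $p$-cohomological dimension of $\cM(S)$ for each prime $p$ (Corollary \ref{corcd}), but it does not show that this dimension is $n$. The question of \cite{Surface} on a generic comparison theorem in all dimensions is not settled here.

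\subsection{Strategy of the proof}

We first study equations $\sum_c\phi_c(v_c)=0$, where the $\phi_c$ are vector-valued forms in separate sets of variables, which we call blocks. If every block has a smooth zero at every point, then local zeros can be glued. To do so, we multiply them by sections that peak at nearby points, using different blocks for neighbouring peaks, and we correct the result by Newton's method. The number of blocks needed depends only on the degree and on the dimension. Peak sections are used here in the spirit of Donaldson \cite{Donaldson}.

Along the locus where the blocks degenerate, we argue by induction on the dimension. This locus may have infinitely many strata, of unbounded complexity. We treat the generic point of each of them by pushing the equation forward to a Hilbert scheme. The result is a Tsen theorem for blocks with good reduction (Theorem~\ref{thgood}).

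A diagonal form does not split into such blocks, because its coefficients may ramify in arbitrary patterns. We show that the valuations of $\cM(S)$ have small value groups modulo $d$. This gives a model on which every reduction of the form has large rank in the sense of Birch \cite{Birch}. On a finer model, we then find orthogonal subbundles with good reduction, by induction on the degree. This last step is an integral version of Brauer's method \cite{Brauer}, in the form it takes in the work of Bik, Draisma and Snowden \cite{BDS}.

\subsection{Structure of the article}

Section \ref{secglue} contains the analysis, and Section \ref{seclg} a local-global principle on Stein spaces. Blocks with good reduction are treated in Section \ref{secgood} and valuations in Section \ref{secval}. Theorem \ref{intromain} is proved in Section~\ref{secforms}, and its applications appear in Section \ref{secappl}.

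\subsection{Conventions}

Stein spaces are reduced, and we use Cartan's Theorems A and B \cite{GR} without comment. If $S$ is irreducible, then $\cM(S)=\Frac(\cO(S))$, and every finite extension of $\cM(S)$ is the field of meromorphic functions of an irreducible Stein space of the same dimension (see \cite[\S1.1]{Surface}). If $\dim S\leq n$, there is a proper injective holomorphic map $S\to\C^{2n+1}$ which is an immersion at nonsingular points \cite{Narasimhan}. Replacing $S$ with its image does not change $\cM(S)$. Valuations are written additively and are trivial on $\C$.

\section{Gluing local zeros}\label{secglue}

\subsection{Blocks}

We fix $d\geq 2$. All the constants below may depend on $d$.

A \emph{block} $\phi:V\to W$ over a $\C$-algebra is a symmetric $d$-linear map $V^d\to W$ between finitely generated modules. We set $\phi(v):=\phi(v,\dots,v)$, and we let $D\phi_v:=d\cdot\phi(v,\dots,v,-)$ be its differential. A zero $v$ of $\phi$ is \emph{free} if $D\phi_v:V\to W$ is onto. Blocks $\phi_c:V_c\to W$ with the same target have a \emph{sum} $\bigoplus V_c\to W$, which has a free zero as soon as one of the $\phi_c$ has one. Whenever we consider several blocks, they have the same target.

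Over a complete noetherian local ring $(R,\km)$, a free zero modulo $\km$ lifts to a free zero. Indeed, if $\phi(v)\in\km^lW$, choose $u\in\km^lV$ with $D\phi_v(u)=-\phi(v)$; then $\phi(v+u)\in\km^{2l}W$.

Blocks of coherent sheaves are defined in the same way. Such a block is \emph{good} at a point if its fiber at this point, which is a block over $\C$, has a free zero. For blocks of vector bundles, this is a Zariski-open condition, and it provides local holomorphic free zeros by the implicit function theorem.

\subsection{The gluing lemma}

Let $Y$ be $\C^m$ with Lebesgue measure $dV$, or $\PP^m$ with the Fubini--Study measure $dV$. The \emph{curvature} of a hermitian line bundle is $i\partial\db\psi$, where $e^{-\psi}$ is the norm of a local frame. Let $L$ be a hermitian line bundle on $Y$ with positive curvature $\omega$. We use H\"ormander's theorem in the following form \cite[VIII, \S6]{Demailly}. If $G$ is a hermitian line bundle with curvature $\geq\omega/2$, and if $f$ is a $\db$-closed $(0,1)$-form with values in $G$, then $\db u=f$ has a solution with $\int|u|^2dV\leq C\int|f|_\omega^2dV$. The solution of minimal norm depends linearly on $f$.

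Let $\phi_c:E_c\to F$ be blocks, for $1\leq c\leq N_0$, where the $E_c$ and $F$ are orthogonal sums of hermitian line bundles. Let $T$ be a positive smooth function on $Y$, and set $r_x:=T(x)^{1/2}$. Given $\lambda,\varepsilon>0$, consider the following conditions.

\begin{enumerate}[(a)]
\item One has $T\geq 1/\varepsilon$ and $\int e^{-T}dV\leq 1$. Both $|\partial T|_\omega$ and $|\partial\db T|_\omega$ are $\leq\varepsilon$. The summands of the $E_c$ and of $F$ have curvature $\geq-\varepsilon\omega$.
\item Each $x\in Y$ is the center of a holomorphic chart $\zeta_x$ onto the ball of radius $10\lambda r_x$. On it, $|T-T(x)|\leq 1$, the form $\omega$ is within a factor $2$ of $i\partial\db|\zeta_x|^2$, and $dV$ is within a factor $e^T$ of Lebesgue measure. The summands of the $E_c$ and of $F$ have frames with norms in $[1/2,2]$, and $L$ has a frame $\sigma_x$ with $\big|\log|\sigma_x|+|\zeta_x|^2\big|\leq 1$.
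\item On this chart, each block $\phi=\phi_c$ has a holomorphic zero $s_x$ such that $D\phi_{s_x}$ has a holomorphic right inverse $R_x$. The norms of $\phi$, $s_x$ and $R_x$ are at most $T^{1/(8d)}$.
\end{enumerate}

\begin{lem}\label{lemglue}
There exist $N_0$, $\lambda$ and $\varepsilon$, depending only on $m$ and $d$, such that the following holds under \textup{(a)}, \textup{(b)} and \textup{(c)}. The sum $\Phi$ of the $\phi_c$ has a zero in $H^0(Y,\bigoplus E_c\otimes L)$ which is free at every point. If $Y=\PP^m$, the differential of $\Phi$ at this zero maps $H^0(Y,\bigoplus E_c\otimes L)$ onto $H^0(Y,F\otimes L^d)$.
\end{lem}

\begin{proof}
Choose a smooth function $g\geq 0$ on $[0,\infty)$ with $g(t)=t$ for $t\leq 4$, with $g(t)\leq t$ and $g'\geq-1/(16d)$, and with support in some interval $[0,A']$. Set $f(t):=\int_0^tg(s)s^{-1}ds$ and $A:=\max f\geq 4$. Define
\[b:=dA+2,\qquad a:=b+dA,\qquad K:=a+3,\]
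and fix $\lambda$ with $\lambda^2>\max(4K+16,A')$. We write $C$ for constants depending only on $m$ and $d$, and we take $\varepsilon$ small with respect to them.

Set $\|u\|_t^2:=\int|u|^2e^{2tT}dV$. Let $0\leq t\leq K+2$, and let $u$ be holomorphic on the ball $\{|\zeta_y|<1\}$. The mean value inequality and (b) give
\begin{equation}\label{mean}
|u(y)|\leq e^{-(t-1)T(y)}\|u\|_t,
\end{equation}
where the norm may be computed on this ball.

\setcounter{Step}{0}
\begin{Step}We choose centers and colour them.\end{Step}

Take a maximal family of disjoint balls $\{|\zeta_x|<r_x/10\}$, and call the points $x$ that occur \emph{centers}. By (b), the balls $\{|\zeta_x|<r_x\}$ around the centers cover $Y$. Comparing volumes in a chart shows that each ball $B_x:=\{|\zeta_x|<\lambda r_x\}$ meets fewer than $N_0$ others, where $N_0$ depends only on $m$ and $\lambda$. Colour the centers by $1,\dots,N_0$ so that balls $B_x$ of the same colour are disjoint. If $x$ has colour $c$, then $s_x$ and $R_x$ refer to the block $\phi_c$. Let $(\theta_x)$ be a partition of unity, with $\theta_x$ supported in $\{|\zeta_x|<2r_x\}$ and $|\db\theta_x|_\omega\leq CT^{-1/2}$.

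\begin{Step}We construct an approximate zero.\end{Step}

Let $\chi_x$ be a cutoff function supported in $B_x$, equal to $1$ on $\{|\zeta_x|\leq\lambda r_x/2\}$, with bounded gradient. Set $\tilde v_c:=\sum_x\chi_xs_x\sigma_x$, where $x$ runs over the centers of colour $c$. Then $\phi_c(\tilde v_c)=0$, and $|\db\tilde v_c|_\omega\leq e^{-(K+3)T}$. By H\"ormander's theorem, there is a holomorphic section $v_c$ of $E_c\otimes L$ with $\|v_c-\tilde v_c\|_{K+2}\leq 1$. We claim that
\begin{equation}\label{close}
|v_c-\tilde v_c|\leq e^{-KT}.
\end{equation}
If $\tilde v_c$ is holomorphic on $\{|\zeta_y|<1\}$, apply \eqref{mean} to $v_c-\tilde v_c$. Otherwise $|\tilde v_c|\leq e^{-(K+3)T}$ on this ball, and one applies \eqref{mean} to $v_c$. Setting $v:=(v_c)$, we deduce that $|\Phi(v)|\leq CTe^{-KT}$, and hence that $\|\Phi(v)\|_a\leq 1/2$.

\begin{Step}We construct a right inverse of $D\Phi_v$.\end{Step}

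Define a smooth function $\rho_c$ by $\rho_c:=T\cdot f(|\zeta_x|^2/T(x))$ on the balls $B_x$ of colour $c$, and by $\rho_c:=AT$ elsewhere. The Levi form of $f(|\zeta|^2)$ has eigenvalues $f'\geq 0$ and $g'\geq-1/(16d)$. By (a) and (b), it follows that
\[(d-1)\,i\partial\db\rho_c\geq-\omega/4.\]
Moreover, $\rho_c\leq|\zeta_x|^2+C$ on $B_x$, and $\rho_c\geq|\zeta_x|^2-C$ on the support of $\theta_x$. As $\rho_c\leq AT\leq KT$, estimate \eqref{close} gives $|v_c|\leq CT^{1/(8d)}e^{-\rho_c}$. Hence
\begin{equation}\label{diff}
|D(\phi_c)_{v_c}|\leq CT^{1/8}e^{-(d-1)\rho_c}.
\end{equation}

Let $\mathsf F$ be the Hilbert space of holomorphic sections $e$ of $F\otimes L^d$ with $\|e\|_a<\infty$. For $e\in\mathsf F$, set $\tilde u_c:=\sum_x\theta_x\sigma_x^{1-d}R_x(e)$, the sum being over the centers of colour $c$. Then $\sum_cD(\phi_c)_{\tilde v_c}(\tilde u_c)=e$, and
\[|\tilde u_c|\leq CT^{1/8}e^{(d-1)\rho_c}|e|,\qquad|\db\tilde u_c|_\omega\leq CT^{-3/8}e^{(d-1)\rho_c}|e|.\]
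Multiply the norm of $E_c\otimes L$ by $T^{1/8}e^{aT-(d-1)\rho_c}$. Its summands then have curvature $\geq\omega/2$. H\"ormander's theorem provides $w_c$, depending linearly on $e$, such that $u_c:=\tilde u_c-w_c$ is holomorphic and
\[\|T^{1/8}e^{-(d-1)\rho_c}w_c\|_a\leq C\|T^{-1/4}e\|_a\leq C\varepsilon^{1/4}\|e\|_a.\]
Set $u:=(u_c)$. These estimates give $\|u\|_b\leq\|e\|_a$. In addition,
\[e-D\Phi_v(u)=\sum_c\big(D(\phi_c)_{\tilde v_c}-D(\phi_c)_{v_c}\big)(\tilde u_c)+\sum_cD(\phi_c)_{v_c}(w_c)\]
has norm $\leq\|e\|_a/2$ in $\mathsf F$, by \eqref{close} and \eqref{diff}. Summing a geometric series yields a linear map $Q$ from $\mathsf F$ to holomorphic sections of $\bigoplus E_c\otimes L$, with $D\Phi_v(Qe)=e$ and $\|Qe\|_b\leq 2\|e\|_a$.

\begin{Step}We correct the approximate zero.\end{Step}

Set $\Psi(u):=\Phi(v+u)-\Phi(v)-D\Phi_v(u)$. If $u$ and $u'$ are holomorphic with $\|u\|_b,\|u'\|_b\leq 2$, then \eqref{mean} gives
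\[\|\Psi(u)-\Psi(u')\|_a\leq C\sup\big(Te^{-(b-1)T+(a-b)T}\big)\|u-u'\|_b\leq\tfrac14\|u-u'\|_b.\]
So $e\mapsto-\Phi(v)-\Psi(Qe)$ is a contraction of the unit ball of $\mathsf F$. Its fixed point $e$ satisfies $\Phi(v+Qe)=0$. By the same estimate, $D\Phi_{v+Qe}\circ Q$ is an automorphism of $\mathsf F$. This proves the last assertion, since $\mathsf F=H^0(Y,F\otimes L^d)$ when $Y=\PP^m$.

Finally, let $x$ be a center of colour $c$. On $\{|\zeta_x|<r_x\}$, the $c$-th component of $v+Qe$ is $\sigma_x(s_x+O(e^{-T}))$. By (c), the differential of $\phi_c$ is onto there.
\end{proof}

\subsection{Stein spaces}

\begin{lem}\label{lemspan}
Let $\cR\subset\cO_S^r$ be a coherent subsheaf on a finite-dimensional Stein space. There are finitely many global sections of $\cR$ whose values span the image $\cR(x)$ of $\cR_x$ in $\C^r$, for all $x\in S$.
\end{lem}

\begin{proof}
The sets $S_i$ on which $\dim\cR(x)=i$ are locally closed analytic subsets. Given finitely many sections, the locus where they fail to span is analytic in each $S_i$. Choose a point on each irreducible component of these loci. By Baire's theorem, $r$ more sections suffice to span $\cR(x)$ at all the chosen points. This lowers the dimension of the loci, and we repeat.
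\end{proof}

\begin{prop}\label{propStein}
Let $S\subset\C^m$ be a closed analytic subset, and let $\cL$ be a coherent sheaf on $S$ generated by finitely many global sections. Let $\phi_c:\cO_S^{a_c}\to\cL$ be $N_0(m)$ blocks that are good at every point. Then their sum has a global zero which is free at every point.
\end{prop}

\begin{proof}
Write $\cL=\cO_{\C^m}^r/\cR$ and lift the $\phi_c$ to blocks on $\C^m$ with target $\cO^r_{\C^m}$. Lemma \ref{lemspan} gives a map $\ell:\cO_{\C^m}^s\to\cR$ whose image at each point $x$ is $\cR(x)$. The blocks $(v,\mu,u)\mapsto\phi_c(v)+\mu^{d-1}\ell(u)$ are good at every point of $\C^m$, as one sees by taking $\mu=1$. It suffices to treat them, so we assume that $S=\C^m$ and $\cL=\cO^r$.

There is an increasing function $\gamma\geq 1$ such that the data in (c) exist on the ball of radius $1/\gamma(|x|^2)$ around $x$, with norms $\leq\gamma(|x|^2)$. Let $\eta>0$ be small. Choose a positive nonincreasing smooth function $h$ on $[0,\infty)$ with
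\[|h'|,|h''|\leq 1\quad\text{and}\quad h(t)\leq\eta\min\big(\gamma(t)^{-4d},(1+t)^{-1}\big).\]
(A rapidly convergent positive combination of cutoff functions will do.) Let $\chi$ satisfy $\chi''=e^{1/h}$ and $\chi'(0)=e^{1/h(0)}$. Take for $L$ the trivial bundle with weight $\psi(z):=\chi(|z|^2)$, and set $T(z):=h(|z|^2)^{-2}$.

As $1/h$ varies by at most $1$ on $[t-h(t)^2,t]\cap[0,\infty)$, one has
\[h^2e^{1/h-1}\leq\chi'\leq(1+t)e^{1/h}.\]
So the eigenvalues of $\omega$ lie between $h^Ce^{1/h}$ and $h^{-C}e^{1/h}$. The third derivatives of $\psi$ are at most $h^{-C}e^{1/h}$, and the first two derivatives of $T$ are at most $h^{-C}$.

Let $\zeta_x$ be affine coordinates centered at $x$ in which $\omega(x)$ is standard. Let $\sigma_x$ be the frame that removes the pluriharmonic part of the second-order Taylor polynomial of $\psi$ at $x$. The chart has euclidean radius at most $h^{-C}e^{-1/(2h)}$, so the Taylor remainder on it is at most $h^{-C}e^{-1/(2h)}$. Conditions (a), (b) and (c) thus hold if $\eta$ is small enough, and Lemma \ref{lemglue} applies.
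\end{proof}

\subsection{Projective schemes}

\begin{prop}\label{propproj}
For all $m\geq 1$, there is an integer $N_1(m)$ with the following property. Let $P$ be a projective variety with a very ample line bundle $\cO(1)$. Let $\phi_c:\cV_c\to\cL$ be $N_1(m)$ blocks of vector bundles on $P$, all good on an open subset $P^\circ$. Let $X\subset P\times B$ be a flat family of closed subschemes of dimension $\leq m$ over a variety $B$, with projection $\pi:X\to B$. Then, for arbitrarily large $j$, the block of vector bundles
\[\textstyle\bigoplus_c\pi_*\cV_c(j)\to\pi_*\cL(dj)\]
is good at all the points of $B^\circ:=\{b\in B\mid X_b\subset P^\circ\}$.
\end{prop}

\begin{proof}
Set $a:=(d-1)(m+1)$. We use one group of $N_0(m)$ blocks for each $\beta\in\mathbb N^{m+1}$ with $|\beta|=a$. We only consider multiples $j$ of $a$ so large that the restrictions of the $\cV_c$ and of $\cL$ to all the $X_b$ are $j$-regular. The direct images are then locally free and commute with base change.

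Fix $b\in B^\circ$. Choose sections $z_0,\dots,z_m$ of $\cO(1)$ with no common zero on $X_b$. They define a finite morphism $f:X_b\to\PP^m$. The blocks $f_*\cV_c\to f_*\cL$ are good everywhere, because free zeros lift over artinian rings. Choose an exact sequence $E'\xrightarrow{\ell}F\to f_*\cL\to 0$ and surjections $E_c\to f_*\cV_c$, where $E'$, $F$ and the $E_c$ are sums of line bundles. If the $E_c$ are sufficiently negative, the $\phi_c$ lift to blocks $E_c\to F$. As before, the blocks $\phi_c(v)+\mu^{d-1}\ell(u)$ on $E_c\oplus\cO\oplus E'$ are good everywhere.

For $j\gg0$, conditions (a), (b) and (c) hold with $L=\cO(j)$, Fubini--Study metrics and $T=(\log j)^2$. Also, $H^0(\PP^m,F(dj))\to H^0(X_b,\cL(dj))$ is onto. By Lemma \ref{lemglue}, the point $b$ belongs for $j\gg0$ to the Zariski-open set $U_j\subset B$ on which the direct image of each group, twisted by $\cO(j)$, is good. By quasi-compactness, finitely many $U_j$ cover $B^\circ$.

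It remains to see that, if $b\in U_j$, the sum of all the groups has a free zero in degree $j+at$ for every $t\geq 1$. Let $v_\beta$ be a free zero of the group indexed by $\beta$, in degree $j$. Then $(z^{t\beta}v_\beta)_\beta$ is a zero in degree $j+at$. By regularity, $H^0(X_b,\cL(dj+dat))$ is spanned by the products of $H^0(X_b,\cL(dj))$ with the monomials $z^\gamma$ of degree $dat$. One has
\[\sum_i\Big\lfloor\frac{\gamma_i}{(d-1)t}\Big\rfloor\geq\frac{da}{d-1}-(m+1)=a,\]
so $z^\gamma$ is divisible by some $z^{(d-1)t\beta}$. This shows that our zero is free.
\end{proof}

A similar use of powers of monomials appears in \cite{FOS}.

\section{A local-global principle}\label{seclg}

\subsection{Localizing at an analytic subset}

Let $S$ be an irreducible Stein space of dimension $\leq n$, and set $A:=\cO(S)$. For $x\in S$, the morphism $A_{\km_x}\to\cO_{S,x}$ is faithfully flat, since Theorem A shows that relations between global functions are generated by global relations. So $A_{\km_x}$ is noetherian of dimension $\leq n$. The same then holds for the localization $A_Z$ of $A$ at the ideal of an irreducible closed analytic subset $Z$. The residue field of $A_Z$ is $\cM(Z)$, and we let $\widehat A_Z$ be its completion.

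For a coherent sheaf $\cF$, set $\cF_Z:=H^0(S,\cF)\otimes_AA_Z$. This is an exact functor with values in finitely generated modules, compatible with products of ideals. One has $\cF_Z=0$ if and only if the support of $\cF$ does not contain $Z$.

\begin{lem}\label{lemCRT}
Let $(Z_i)$ be a locally finite family of distinct irreducible closed analytic subsets of the same dimension. Let $\km_i$ be the maximal ideal of $A_{Z_i}$. Given $f_i\in\cF_{Z_i}$ and integers $t_i$, there exist $f\in H^0(S,\cF)$ and units $\epsilon_i$ of $A_{Z_i}$ such that $f\equiv\epsilon_if_i$ modulo $\km_i^{t_i}\cF_{Z_i}$ for all $i$.
\end{lem}

\begin{proof}
We may assume that the $f_i$ are global sections. The support of the cokernel of $\cF\to\bigoplus_i\cF/\cI_{Z_i}^{t_i}\cF$ contains no $Z_i$. By Baire's theorem, this cokernel is killed by some $g\in A$ that vanishes identically on no $Z_i$. Lift $(gf_i)_i$ to a section of $\cF$.
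\end{proof}

\subsection{The local-global principle}

\begin{thm}\label{thlg}
For all $n\geq 1$, there is an integer $N_2(n)$ with the following property. Let $S\subset\C^{2n+1}$ be an irreducible closed analytic subset of dimension $\leq n$. Let $\delta\in A=\cO(S)$ be nonzero, with zero set $\Delta$. Let $\phi_c:A^{a_c}\to A^r$ be $N_2(n)$ blocks such that:
\begin{enumerate}[(i)]
\item each $\phi_c$ is good at all the points of $S\setminus\Delta$;
\item each $\phi_c$ has a free zero over $\widehat A_Z[1/\delta]$, for all irreducible closed analytic subsets $Z\subset\Delta$.
\end{enumerate}
Then the sum of the $\phi_c$ has a free zero over $\cM(S)$.
\end{thm}

\begin{proof}
We view any group of blocks as a single block $\phi:V\to W$, and we use the same letters for sheaves and for their localizations. The following consequence of Nakayama's lemma will be used repeatedly. If $\kc W\subset D\phi_v(V)$ at a point of $\Delta$ for some ideal $\kc$, then the same holds for every $v'\equiv v$ modulo $\delta\kc V$.

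\setcounter{Step}{0}
\begin{Step}We construct approximate zeros along $\Delta$.\end{Step}

Set $\nu_{n-1}:=0$ and $\nu_{e-1}:=(n+1)\nu_e+1$. We prove the following claim by descending induction on $e\in\{n-1,\dots,-1\}$. \emph{Let $k\geq 2$, and consider finitely many groups of $\nu_e$ blocks. There exist a coherent ideal $\kc$ with zero set in $\Delta$, a closed analytic subset $Z\subset\Delta$ of dimension $\leq e$, and a global section $v$ for each group, such that
\begin{equation}\label{Hensel}
\phi(v)\in\delta\kc^kW\quad\text{and}\quad\kc W\subset D\phi_v(V)
\end{equation}
at all the points of $\Delta\setminus Z$.} The second condition, together with the first, is the hypothesis of Tougeron's implicit function theorem \cite{Tougeron}.

For $e=n-1$, take $Z=\Delta$. To pass from $e$ to $e-1$, split each group into $n+1$ \emph{old groups} of $\nu_e$ blocks, indexed by $0\leq s\leq n$, and one \emph{new block}. Apply the claim to all the old groups, with $k+1$ in place of $k$. Let $(Z_i)$ be the components of $Z$ of dimension $e$.

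We first work in $R:=A_{Z_i}$, with maximal ideal $\km$. The ideal $\kc$ of $R$ contains a power of $\delta$. By (ii) and homogeneity, each new block has a zero $\hat w\in\delta\kc^k\widehat V$ over $\widehat R$ with $\delta^l\widehat W\subset D\phi_{\hat w}(\widehat V)$. We take the same $l\geq 1$ for all of them, with $\delta^l\in\kc$, and we set $h:=kl+1$. Choose $q_0,\dots,q_n$ generating an $\km$-primary ideal.

Consider an old group of index $s$, with its section $v$. Set $V_v:=D\phi_v^{-1}(\kc W)$. The sheaves that measure the failure of \eqref{Hensel} along $\Delta$ are supported in $Z$. Hence, for some $t_0$,
\[\km^{t_0}\phi(v)\subset\delta\kc^{k+1}W\quad\text{and}\quad\km^{t_0}\kc W\subset D\phi_v(V_v)+\delta^h\kc W.\]
Let us work over $R':=(R/\delta^h)[1/q_s]$, where $\delta$ is nilpotent. If $v'\equiv v$ modulo $\delta\kc V$, then $D\phi_{v'}$ maps $V_v\otimes R'$ onto $\kc(W\otimes R')$. If moreover $\phi(v')\in\delta^j\kc^{k+1}W$, we can add an element of $\delta^j\kc^kV$ to $v'$ so as to get $\phi(v')\in\delta^{2j}\kc^{2k}W$. After finitely many steps, we obtain a zero over $R'$. Clearing denominators gives $w=q_s^Mv+u$, with $M\geq t_0$ and $u\in\delta\kc^kV$ over $R$, such that
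\[\phi(w)\in\delta^hW\quad\text{and}\quad q_s^{M'}\kc W\subset D\phi_w(V_v)+\delta^hW\]
for some $M'$. Choose $M''$ such that $\km^{M''}\subset(q_0^{M'},\dots,q_n^{M'})$ for the exponents $M'$ of all the old groups. Set $t:=kM''+1$ and
\[\kc':=\delta^lR+\km^{M''}\kc.\]

We now globalize, for all $i$ at once, by means of Lemma \ref{lemCRT}. For each old group, choose a global section $(Q,U)$ of $\cO_S\oplus\delta\kc^kV$ that agrees with $(q_s^M,u)$ modulo $\km^{t+t_0}$, up to a unit $\epsilon$. Set $w':=Qv+U$. For each new block, choose a global section $w'$ of $\delta\kc^kV$ that agrees with $\hat w$ modulo $\km^t$, up to a unit. The functions $Q$ can be altered by sections of an ideal with zero set $\bigcup Z_i$. By Baire's theorem, we may thus ensure that the $n+1$ functions $Q$ attached to a given group have no common zero outside $Z$. Let $v'$ be the section, for this group, formed by all its vectors $w'$.

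At a point of $\Delta\setminus Z$, the section $v'$ satisfies \eqref{Hensel} for $\kc$ and $k$. Indeed, all the terms $\phi(w')$ lie in $\delta\kc^kW$, and one of the functions $Q$ is a unit.

Let us check \eqref{Hensel} over $R$, with $\kc'$ in place of $\kc$. For an old group, set $\Lambda:=\km^{t_0}v+\delta\kc^kV$. The multilinear map $\phi$ sends $\Lambda^d$ into $\delta\kc^kW$ and $\Lambda^{d-1}\times V_v$ into $\kc W$. As $w\in\Lambda$ and $w'-\epsilon w\in\km^t\Lambda$, one has
\[\phi(w')\in\delta^hW+\km^t\delta\kc^kW\quad\text{and}\quad(D\phi_{w'}-D\phi_{\epsilon w})(V_v)\subset\km^t\kc W.\]
The same inclusions hold for a new block over $\widehat R$, with $\hat w$ and $V$ in place of $w$ and $V_v$. Summing over the group, we get $\phi(v')\in\delta\kc'^kW$, and
\[\kc'W\subset D\phi_{v'}(V)+\delta^hW+\km^t\kc W\subset D\phi_{v'}(V)+\km\kc'W.\]
Nakayama's lemma and the faithful flatness of $\widehat R$ conclude the verification.

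Finally, the ideals $\kc'$ are the localizations of the coherent ideal
\[\textstyle\bigcap_i\big((\delta^{l_i}\cO_S\cap\kc)+\cI_{Z_i}^{M''_i}\kc\big),\]
which we take equal to $\kc$ outside $\bigcup Z_i$. For this ideal, the locus in $\Delta$ where \eqref{Hensel} fails is analytic, is included in $Z$, and contains no $Z_i$. The claim follows.

\begin{Step}We improve the precision.\end{Step}

Set $N_2(n):=\nu_{-1}N_0(2n+1)$, and apply the claim with $e=-1$ and $k=2$ to $N_0(2n+1)$ groups. By Lemma \ref{lemspan}, there is an ideal $\ka\subset\kc$ with the same zero set as $\kc$ that is generated by finitely many global functions. Set $\kb:=\delta^2\ka^3$.

Fix a group and start from $v_1:=v$. Suppose that $v_j\equiv v$ modulo $\delta\kc V$ and that $\phi(v_j)\in\delta^j\kc^2W+\kb W$. As $W/\kb W$ is supported on $\Delta$, there is a global section $u$ of $\delta^j\kc V$ with $D\phi_{v_j}(u)\equiv-\phi(v_j)$ modulo $\kb W$. Set $v_{j+1}:=v_j+u$. The sequence $(v_j)$ is locally stationary in $V/\kb V$. Lifting its limit, we may assume that $\phi(v)\in\kb W$ on $S$, and that $\ka W\subset D\phi_v(V)$ along $\Delta$.

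\begin{Step}We reduce to Proposition \ref{propStein}.\end{Step}

Set $\cL:=\delta\ka^3W$. For each group, choose finitely many global sections $u_\alpha$ of $\delta\ka^2V$ such that the $D\phi_v(u_\alpha)$ lie in $\cL$ and generate $\cL/\delta\cL$. Include among them generators of $\delta\ka^3V$. Then
\[\textstyle(\mu,(y_\alpha))\mapsto\phi(\mu v+\sum y_\alpha u_\alpha)\]
is a block with values in $\cL$. Modulo $\delta\cL$, it is equal to $\mu^{d-1}\sum y_\alpha D\phi_v(u_\alpha)$, so it is good along $\Delta$. It is good outside $\Delta$ by (i), because there $\cL=W$ and the $u_\alpha$ generate $V$. By Proposition \ref{propStein}, the sum of these blocks has a global zero that is free at every point. It yields a zero of $\sum\phi_c$ that is free outside $\Delta$, hence over $\cM(S)$.
\end{proof}

\section{Blocks with good reduction}\label{secgood}

\subsection{Visible points}

Let $S$ be an irreducible Stein space, let $P$ be a complex projective variety, and let $X\subset P_{\cM(S)}$ be a closed subscheme. The homogeneous polynomials with coefficients in $\cO(S)$ that vanish on $X$ define an analytic subset of $S\times P$. The points of its image in $P$ are said to be \emph{visible from} $X$.

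If $X$ is a point $b\in P(\cM(S))$, this analytic subset is the closure of the graph of the meromorphic map $b$ (by relative ampleness and Theorem A). It has the same dimension as $S$. Visible points are then unchanged when $S$ is replaced with its image in $\C^{2n+1}$.

\begin{thm}\label{thgood}
For all $n\geq 0$, there is an integer $N_3(n)$ with the following property. Let $S$ be an irreducible Stein space of dimension $\leq n$, let $P$ be a projective variety, and let $b\in P(\cM(S))$. Consider $N_3(n)$ blocks of vector bundles on $P$ that are good at all the points visible from $b$. Then the fiber of their sum at $b$ has a free zero over $\cM(S)$.
\end{thm}

We prove it by induction on $n$, with $N_3(0)=1$, together with the next proposition.

\subsection{Zeros over complete local rings}

Let $S$ be irreducible Stein of dimension $\leq n$, and let $\delta\in A=\cO(S)$ be nonzero. Let $Z\subset\{\delta=0\}$ be an irreducible closed analytic subset. Set $R:=\widehat A_Z$ and $\kappa:=\cM(Z)$. Consider a morphism $b:\Spec R[1/\delta]\to P$ to a projective variety, such that $b^*\cO(1)$ is trivial. Let $Y\subset P_R$ be the schematic closure of its graph, and let $X_0\subset P_\kappa$ be the special fiber of $Y$.

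\begin{prop}\label{proplocal}
Consider $N_1(n)N_3(n-1)$ blocks of vector bundles on $P$ that are good at all the points visible from $X_0$. Then the pull-back of their sum by $b$ has a free zero over $R[1/\delta]$.
\end{prop}

\begin{proof}
The dimension inequality shows that $\dim X_0\leq\dim R\leq n$. Let $B$ be the reduced closure of the point $[X_0]$ in the Hilbert scheme of $P$, and let $X\to B$ be the universal family.

Let $(z,h)\in Z\times B$ lie in the closure of the graph of $[X_0]$. If a polynomial $F$ over $\cO(Z)$ vanishes on $X_0$, then $F(z,-)$ vanishes at all the points of $X_h$. Indeed, this is a closed condition on $(z,h)$ since $X\to B$ is flat, hence open, and it holds at the general point of the graph. So the blocks are good on $X_h$ whenever $h$ is visible from $[X_0]$.

Divide the blocks into $N_3(n-1)$ groups. By Proposition \ref{propproj} and its proof, for all sufficiently large and divisible $j$, each group induces a block on $B$ that is good at the points visible from $[X_0]$. Let $\cV\to\cL$ be the sum of all the blocks. By Theorem~\ref{thgood} for $Z$, the block $H^0(X_0,\cV(j))\to H^0(X_0,\cL(dj))$ has a free zero over $\kappa$. For $j$ large, it is the reduction of the block $H^0(Y,\cV(j))\to H^0(Y,\cL(dj))$ over $R$, by Serre vanishing. Lift the free zero to $R$ and invert $\delta$.
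\end{proof}

\begin{proof}[Proof of Theorem \ref{thgood}]
We may assume that $S\subset\C^{2n+1}$. Choose an affine open neighborhood $U$ of $b$ in $P$ on which $\cO(1)$ and all the bundles are trivial. For some nonzero $\delta\in A$, the point $b$ extends to a morphism $\Spec A[1/\delta]\to U$. Pulling back the blocks and multiplying them by a common power of $\delta$, we get blocks over $A$. They are good outside $\{\delta=0\}$.

Let $Z\subset\{\delta=0\}$ be irreducible, and define $Y$ and $X_0$ as above. A polynomial over $A$ that vanishes at $b$ vanishes on $Y$, so its restriction to $Z$ vanishes on $X_0$. The points visible from $X_0$ are therefore visible from $b$. By Proposition \ref{proplocal}, any group of $N_1(n)N_3(n-1)$ blocks satisfies the hypotheses of Theorem \ref{thlg}. It suffices to set $N_3(n):=N_1(n)N_2(n)N_3(n-1)$.
\end{proof}

\section{Valuations and lattices}\label{secval}

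\subsection{Value groups}

The field $\cM(S)$ has many valuations that are not centered at a point of $S$. They are nevertheless controlled by the next result.

\begin{prop}\label{propval}
For all $n\geq 0$, there is an integer $M_n$ such that $|\Gamma/d\Gamma|\leq M_n$ for the value group $\Gamma$ of any valuation of $\cM(S)$, where $S$ is any irreducible Stein space of dimension $\leq n$.
\end{prop}

\begin{proof}
We argue by induction, with $M_0=1$. Assume that $S\subset\C^{2n+1}$, and set $M:=d^nM_{n-1}$ and $k:=2MN_3(n)$. Let $a_1,\dots,a_k\in A$ be nonzero, and write $a_I:=\prod_{i\in I}a_i$. We will show that the form
\begin{equation}\label{Pfister}
\textstyle\sum_{I\subset\{1,\dots,k\}}a_Ix_I^d
\end{equation}
has a nontrivial zero over $\cM(S)$. This gives $M_n=3^k$. Indeed, if $|\Gamma/d\Gamma|>3^k$, one can choose the $a_i$ one after the other so that the values of the $a_I$ are distinct modulo $d$. Then \eqref{Pfister} has no nontrivial zero.

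Split $\{1,\dots,k\}$ into $2N_3(n)$ \emph{parts} of size $M$, and arrange the parts in pairs. To each pair, attach the block $\sum a_Ix_I^d$, where $I$ runs over the nonempty subsets of one part or the other. The sum of these blocks is a subform of \eqref{Pfister}. They are good outside the zero set of $\delta:=a_1\cdots a_k$. Fix $Z\subset\{\delta=0\}$ irreducible, and let $\km$ be the maximal ideal of $R=\widehat A_Z$. By Theorem \ref{thlg}, it suffices to show that the sum of any $N_1(n)N_3(n-1)$ of our blocks has a free zero over $R[1/\delta]$.

\setcounter{Step}{0}
\begin{Step}We find monomials whose values are divisible by $d$.\end{Step}

Let $\mathcal W$ be the set of valuations $w$ of the residue fields of $R[1/\delta]$ such that $w>0$ on $\km$. It is compact for the constructible topology of the valuation spectrum \cite[\S2]{Huber}. For $\tau=(g_0,g_1,l)\in R^2\times\mathbb N$, set
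\[\gamma_\tau(w):=\min(w(g_0),w(\delta^l))-\min(w(g_1),w(\delta^l)).\]
We claim that, for each $w\in\mathcal W$ and each part, there exist a nonempty subset $I$ of this part and a triple $\tau$ such that
\begin{equation}\label{tie}
w(a_I)+d\gamma_\tau(w)=0.
\end{equation}

Let $H$ be the convex subgroup generated by $w(\delta)$. As $\delta R\subset\km$, one has $w>-w(\delta)$ on $R$. The elements of $R$ whose values exceed all those of $H$ thus form a prime ideal $\kp$, and $w$ induces a valuation on $\Frac(R/\kp)$. Let $V$ be its ring and $\Gamma'\subset H$ its value group, which contains the $w(a_i)$.

The ring $V_1$ generated by $V$ and $R/\kp$ is a valuation ring. Its elements have the form $vr$ with $v\in V$ and $r\in R/\kp$. As $w>0$ on $\km$, it follows that $V_1$ dominates $R/\kp$. By Abhyankar's inequality \cite{Abhyankar}, the rational rank of its value group and the transcendence degree of its residue field over $\kappa=\cM(Z)$ add up to at most $n$. So $V$ induces a valuation of $\kappa$, with value group $\Gamma_0\subset\Gamma'$, and $\Gamma'/\Gamma_0$ has rational rank $t\leq n$. Now $\Gamma'$ is a filtered union of groups containing $\Gamma_0\oplus\Z^t$ with finite index. For torsion-free groups $G$, the order of $G/dG$ is insensitive to finite index. Hence $|\Gamma'/d\Gamma'|\leq d^nM_{n-1}=M$.

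Any sequence of $M$ elements in a group of order $\leq M$ has a nonempty subsequence with sum zero. So there are $I$ and $g_0,g_1\in R\setminus\kp$ with $w(a_I)=d(w(g_1)-w(g_0))$. Taking $l$ large proves the claim. Condition \eqref{tie} is constructible, so finitely many triples $\tau$ suffice for all $w$. We fix them.

\begin{Step}We construct a model with good reduction.\end{Step}

The $a_i$ and the entries $g_0,g_1$ of our triples define a morphism
\[\Spec R[1/\delta]\to U:=\mathbb G_m^k\times\mathbb A^s.\]
We use the same letters for the coordinates of $U$. On a smooth projective compactification $P$ of $U$, the fractional ideals $(g_0,\delta^l)$ and $(g_1,\delta^l)$ are trivial over $U$. After blowing up outside $U$, they are invertible. Set
\[\kg_\tau:=(g_0,\delta^l)(g_1,\delta^l)^{-1}\quad\text{and}\quad\kb_{I,\tau}:=a_I\kg_\tau^d.\]
After blowing up again, the $\cO_P+\kb_{I,\tau}$ are invertible too. Locally, $\kb_{I,\tau}$ then contains $\cO_P$ or is contained in it. The line bundle $\Lambda_{I,\tau}:=\kg_\tau(\cO_P+\kb_{I,\tau})^{-1}$ therefore satisfies $a_I\Lambda_{I,\tau}^d\subset\cO_P$, with equality where $\kb_{I,\tau}=\cO_P$. As $P$ is normal, the formulas $\sum_Ia_I(\sum_\tau x_{I,\tau})^d$ define blocks $\bigoplus\Lambda_{I,\tau}\to\cO_P$, one for each pair of parts.

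Since $\mathrm{Pic}(U)=0$, we are in the setting of Proposition \ref{proplocal}. A point $y$ visible from $X_0$ lies in the Zariski closure of the image of $X_0$ in $P$. So $y$ is a specialization of the image of a point of $X_0$, which is itself a specialization of a point of $\Spec R[1/\delta]$ in $Y$. Composing two valuations that realize these specializations gives $w\in\mathcal W$ with center $y$ on $P$. If \eqref{tie} holds, then $\kb_{I,\tau}=\cO_P$ at $y$. The fiber at $y$ of each block thus has a subform $\alpha x^d+\alpha'x'^d$ with $\alpha\alpha'\neq 0$, with one term for each of its two parts. So the blocks are good at $y$. Apply Proposition~\ref{proplocal} and set $x_I:=\sum_\tau x_{I,\tau}$.
\end{proof}

\subsection{Lattices for diagonal forms}

A \emph{model} of $\cM(S)$ is a projective variety $P$ with an embedding $\C(P)\subset\cM(S)$ over $\C$. Its \emph{visible points} are those visible from the associated point of $P(\cM(S))$. A \emph{finer} model is a model with a compatible morphism to $P$. This morphism sends visible points to visible points.

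\begin{prop}\label{proplattice}
Let $S$ be irreducible Stein of dimension $\leq n$. Set $M:=M_n$, and let $a_1,\dots,a_N\in\cM(S)^*$ with $N\geq M^MR$ for some $R\geq 1$. There exist a model and invertible fractional ideals $\cL$ and $\Lambda_i$ on it such that $a_i\Lambda_i^d\subset\cL$ for all $i$, with equality at each point for at least $R$ indices.
\end{prop}

\begin{proof}
At each valuation of $\cM(S)$, the indices fall into at most $M$ classes such that $a_ig^d/a_j$ is a unit for some $g$ when $i$ and $j$ are in the same class. By quasi-compactness of the Riemann--Zariski space, finitely many functions $g$ suffice. Choose a smooth model $P$ on which they are defined, as well as the $a_i$, and on which the $a_ig^d/a_j$ are morphisms to $\PP^1$.

Say that $i\sim j$ at $y\in P$ if $\dv(a_i/a_j)$ is divisible by $d$ near $y$. This is an open condition on $y$. Every point is the center of a valuation of $\cM(S)$, so there are at most $M$ classes at each point. Let $U_r$ be the open set where there are at most $r$ classes. We construct by induction an integrally closed fractional ideal $\ka_r$ on $U_r$ with the following property. \emph{At each point $y$, it is the integral closure of an ideal generated by elements $a_ig^d$, where the class of $i$ at $y$ has at least $N/M^{r-1}$ elements.}

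Take $\ka_1:=(a_1)$. Suppose that $\ka_r$ has been constructed. For each partition $\pi$ of the indices into $r+1$ sets, let $W_\pi$ be the open set on which each set of $\pi$ lies in a single class. The $W_\pi$ and $U_r$ cover $U_{r+1}$, and the $W_\pi$ only meet each other inside $U_r$.

Choose an index $i$ in each set of $\pi$ that has at least $N/M^r$ elements. On $W_\pi\cap U_r$, the sheaf $\kg_i:=\{g\mid a_ig^d\in\ka_r\}$ is a coherent fractional ideal, because it is the direct image of a line bundle on a log resolution of $\ka_r$. Extend it to $W_\pi$, and define $\ka_{r+1}$ on $W_\pi$ as the integral closure of $\sum_ia_i\kg_i^d$. It has the required property. It also agrees with $\ka_r$ on $W_\pi\cap U_r$. Indeed, a class with at least $N/M^{r-1}$ elements contains one of the chosen indices $i$, so each of the given generators of $\ka_r$ lies in some $a_i\kg_i^d$. These sheaves therefore glue.

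Pass to a finer smooth model on which $\ka_M$ generates an invertible ideal $\cL=\cO(-D)$. At each point, $\cL$ is generated by one of the elements $a_ig^d$. So $D-\dv(a_j)$ is divisible by $d$ near this point for at least $R$ indices $j$. It remains to set $\Lambda_j:=\cO(-\lceil(D-\dv(a_j))/d\rceil)$.
\end{proof}

\section{Forms in many variables}\label{secforms}

In this section, $S$ is an irreducible Stein space of dimension $\leq n$, and $E:=\cM(S)$. No constant depends on $S$.

\subsection{Generic frames}

A \emph{system} on a complex vector space $V$ is a family $f=(f_1,\dots,f_\rho)$ of forms of degrees $d_i\geq 1$. Its \emph{rank} is the least codimension of the set $\{\nabla g=0\}$, where $g$ runs over the nontrivial linear combinations of forms $f_i$ of a same degree. The empty set has infinite codimension, so for linear forms, large rank means linear independence. The rank can only decrease by restriction to a linear subspace.

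We identify forms with symmetric multilinear maps. For $v=(v_1,\dots,v_k)\in V^k$, we write $v^\alpha$ for the list in which $v_l$ is repeated $\alpha_l$ times. We say that $v$ is \emph{independent} for $f$ if the linear forms $f_i(v^\alpha,-)$, with $|\alpha|=d_i-1$, are linearly independent.

\begin{lem}\label{lemrank}
\begin{enumerate}[(i)]
\item If $f$ has rank $\geq R$, the $k$-tuples that are not independent have codimension $\geq R-c$ in $V^k$, where $c$ depends only on $k$ and the $d_i$.
\item Among the systems of $\rho$ forms of given degrees on $\C^M$, those of rank $<R$ have codimension $\geq M-R-\rho$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $c$ be the number of pairs $(i,\alpha)$. It suffices to show that, for fixed $(\lambda_{i,\alpha})\neq 0$, the equation $\sum\lambda_{i,\alpha}f_i(v^\alpha,-)=0$ defines a set of codimension $\geq R$. Give the $v_l$ positive weights for which the $v^\alpha$ have distinct weights. Keeping only the terms of highest weight does not decrease the dimension of the set of solutions. The equation becomes $g(v^\alpha,-)=0$, where $g$ is a nontrivial combination of forms of degree $|\alpha|+1$. If $\alpha=0$, it has no solution. Otherwise it defines a cone, which meets the diagonal $V\subset V^k$ along $\{\nabla g=0\}$. Its codimension is therefore $\geq R$.

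(ii) We may assume that $M\geq R$. If the rank is $<R$, then $\nabla g(v)=0$ for some combination $g$ and some nonzero $v\in\C^R\subset\C^M$. The coefficients of the combination and $v$ depend on at most $\rho+R$ parameters. Once they are fixed, this equation imposes $M$ independent linear conditions on the system.
\end{proof}

\begin{lem}\label{lemKleiman}
Let $\cV$ be a vector bundle on a model. Let $\Sigma$ be a constructible subset of the total space of $\cV^{\oplus M}$, stable under scaling, whose fibers at the visible points have codimension $>n$. There exist a line bundle $\cH$ and a map $\cH^{\oplus M}\to\cV$ that avoids $\Sigma$ at all the visible points.
\end{lem}

\begin{proof}
Choose $\cH$ so that $H:=\mathrm{Hom}(\cH^{\oplus M},\cV)$ generates $(\cV\otimes\cH^{-1})^{\oplus M}$. Let $Y\subset S\times P$ be the closure of the graph, which has dimension $\leq n$. The pairs $(y,h)\in Y\times H$ with $h(y)\in\Sigma$ form a countable union of manifolds of dimension $<\dim H$. Their projection to $H$ has measure zero.
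\end{proof}

A \emph{system} on a model is a family of forms on a vector bundle $\cV$, with values in line bundles. We say that it has rank $\geq R$ if its fibers at all the visible points do.

\begin{lem}\label{lemgeneric}
Fix $M$ and the degrees of a system $f$ on a model, and assume that the rank of $f$ is large enough. Let $\Sigma$ be a constructible set of systems on $\C^M$ of codimension $>n$, stable under scaling of each form. There is a map $\cH^{\oplus M}\to\cV$ such that the pull-back of $f$ avoids $\Sigma$ at all the visible points.
\end{lem}

\begin{proof}
The map sending $v\in V^M$ to the system $f(\sum x_lv_l)$ on $\C^M$ is a submersion at independent tuples. By Lemma \ref{lemrank} (i), the inverse image of $\Sigma$ has codimension $>n$. Apply Lemma \ref{lemKleiman}.
\end{proof}

\subsection{Solving equations without killing a linear form}

Let $(\mathrm T_e)$ be the statement of Theorem \ref{intromain} for our fixed $n$, for degrees $\leq e$, and for all $r$.

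\begin{lem}\label{lemlinear}
Assume that $(\mathrm T_e)$ holds. For all $\rho$, there is an integer $R(e,\rho)$ with the following property. Let $(h_1,\dots,h_{\rho'},\ell)$ be a system of rank $\geq R(e,\rho)$ on a model, with $\rho'\leq\rho$, $\deg h_i\leq e$ and $\deg\ell=1$. On a finer model, there is a map of vector bundles $\cU\to\cV$ such that the $h_i$ vanish identically on $\cU$ and $\ell|_\cU$ is nonzero at every visible point.
\end{lem}

\begin{proof}
If $e=1$, the common kernel of the $h_i$ at the generic point extends to a subbundle $\cU$ on a finer model. At the visible points, the $h_i$ and $\ell$ are linearly independent. So $\cU$ is the common kernel of the $h_i$ there, and $\ell|_\cU\neq 0$.

Let $e\geq 2$. Set $d_i:=\deg h_i$, and define
\[s:=\rho+n+2,\qquad R':=R(e-1,\rho s),\qquad k:=R'+\rho s+n+1.\]
The vanishing of the system on the span of $k$ vectors is expressed by a bounded number of equations of degree $\leq e$. By $(\mathrm T_e)$, there is an integer $M$ such that these equations can be solved over $E$, one vector at a time, with the $l$-th vector nonzero in a prescribed copy of $E^M$.

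Consider the $k$-tuples of linear maps $\C^M\to V$ that send some $k$-tuple of nonzero vectors to a tuple that is not independent. By Lemma \ref{lemrank} (i), they have codimension $>n$ if the rank is large. By Lemma \ref{lemKleiman}, we find $k$ maps $\cH^{\oplus M}\to\cV$ that avoid this locus at the visible points. Choose nonzero vectors $x_1,\dots,x_k$ in their sources over $E$, such that the system vanishes on their span. On a finer model, each $x_l$ spans a line subbundle of the corresponding source. Let $\Pi$ be the direct sum of these line bundles. The system vanishes on $\Pi$, and $(x_1,\dots,x_k)$ is independent at every visible point.

We now choose $u=(u_1,\dots,u_s):\cH'^{\oplus s}\to\cV$ such that, at the visible points:
\begin{enumerate}[(i)]
\item the forms $x\mapsto h_i(u_a,x,\dots,x)$ on $\Pi$, for $d_i\geq 2$ and $1\leq a\leq s$, have rank $\geq R'$;
\item the linear forms among the $h_i$, together with $\ell$, are independent on $\cH'^{\oplus s}$.
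\end{enumerate}
This is possible by Lemma \ref{lemKleiman}. Indeed, by independence, the forms in (i) and (ii) are surjective linear functions of $u$. Condition (i) thus fails in codimension $\geq k-R'-\rho s>n$ by Lemma \ref{lemrank} (ii), and condition (ii) fails in codimension $\geq s-\rho>n$.

Let $t_1,\dots,t_s$ be the last $s$ coordinates of $\Pi\oplus\cH'^{\oplus s}$. As $h_i$ vanishes on $\Pi$, one can write $h_i=\sum_at_ah_{i,a}$ on this bundle when $d_i\geq 2$. The form $h_{i,a}$ has degree $d_i-1$, and its restriction to $\Pi$ is $d_ih_i(u_a,x,\dots,x)$. Consider the system formed by the $h_{i,a}$, the linear $h_i$, and $\ell$. The forms of the last two kinds vanish on $\Pi$, so (i) and (ii) show that this system has rank $\geq R'$. Its degrees are $\leq e-1$, and we conclude by induction.
\end{proof}

\subsection{Proof of the main theorem}

\begin{thm}\label{thmain}
The statement $(\mathrm T_d)$ holds for all $n$ and $d$.
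\end{thm}

\begin{proof}
We argue by induction on $d$, the case $d=1$ being linear algebra. Brauer's theorem \cite{Brauer} states the following. If, for each $e\leq d$, all diagonal forms of degree $e$ in $n_e$ variables over a field have a nontrivial zero, then so do all systems of $r$ forms of degrees $\leq d$ in enough variables, in terms of $r$ and the $n_e$ only. So it suffices to treat a diagonal form $f=\sum_{i=1}^Na_ix_i^d$ with $a_i\in E^*$, assuming $(\mathrm T_{d-1})$.

By Proposition \ref{proplattice}, $f$ extends to a form $\cV=\bigoplus\Lambda_i\to\cL$ on a model, whose rank is as large as we like if $N$ is large. Set $K:=N_3(n)$. We will construct $2K$ vector bundles mapping to $\cV$ that are mutually orthogonal for $f$, and on each of which $f$ is nonzero at every visible point.

\setcounter{Step}{0}
\begin{Step}We choose a frame.\end{Step}

Vectors $x_1,\dots,x_{2K}$ are \emph{orthogonal} if $f(x^\alpha)=0$ whenever $x^\alpha$ involves at least two of them. These equations have degree $\leq d-1$ in each $x_c$. By $(\mathrm T_{d-1})$, there is an integer $M$ such that they can be solved over $E$, one vector at a time, with $x_c$ nonzero in a prescribed copy of $E^M$.

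Consider a form $f'$ of degree $d$ on a space $\bigoplus_{c=1}^{2K}(G_c\oplus H_c)$, where $G_c=\C^M$ and $H_c=\C^{M_c'}$. Fix nonzero vectors $x_c\in G_c$. Let $\mu$ run over the monomials of degree $1\leq|\mu|\leq d-1$ in $x_1,\dots,x_{2K}$ and in the basis vectors of $H_1,\dots,H_{c-1}$ that are not powers of $x_c$. Define forms on $H_c$ by
\begin{equation}\label{polars}
h_\mu(v):=f'(\mu,v,\dots,v)\quad\text{and}\quad\ell(v):=f'(x_c,\dots,x_c,v).
\end{equation}
Their number $\rho_c$ does not depend on $M_c'$, and this system is a surjective linear function of $f'$. Choose the $M_c'$ one after the other so that
\[M_c'>R(d-1,\rho_c)+\rho_c+2KM+n.\]
Let $\Sigma$ be the set of forms $f'$ such that, for some $c$ and some nonzero $x_1,\dots,x_{2K}$, the system \eqref{polars} has rank $<R(d-1,\rho_c)$. By Lemma \ref{lemrank} (ii), $\Sigma$ has codimension $>n$. By Lemma \ref{lemgeneric}, if $N$ is large, there is a map
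\[\textstyle\cH\otimes\bigoplus_c(G_c\oplus H_c)\to\cV\]
such that the pull-back of $f$ avoids $\Sigma$ at all the visible points.

\begin{Step}We construct orthogonal blocks.\end{Step}

Choose orthogonal nonzero vectors $x_c\in G_c\otimes E$. On a finer model, they span line subbundles $\mathcal N_c\subset\cH\otimes G_c$. Then \eqref{polars} is a system on $\cH\otimes H_c$ of rank $\geq R(d-1,\rho_c)$. By Lemma \ref{lemlinear}, after refining the model again, there are maps $\cU_c\to\cH\otimes H_c$ on which the $h_\mu$ vanish and $\ell$ is nonzero at every visible point. Set $\mathcal B_c:=\mathcal N_c\oplus\cU_c$.

The pull-back of $f$ to $\bigoplus\mathcal B_c$ is the sum of its restrictions to the $\mathcal B_c$. Indeed, consider a term of its expansion involving at least two of the $\mathcal B_c$. If it only involves the $\mathcal N_c$, it vanishes by orthogonality of the $x_c$. Otherwise, let $c$ be the largest index such that $\cU_c$ occurs. The term then vanishes because the $h_\mu$ vanish on $\cU_c$.

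At a visible point, each $f|_{\mathcal B_c}$ is nonzero, since $\ell|_{\cU_c}$ is. It thus takes all complex values. Choose vectors of $\mathcal B_{2c-1}$ and $\mathcal B_{2c}$ on which $f$ takes the values $1$ and $-1$. Their sum is a zero of $f$, which is free by Euler's identity. The $K$ blocks $\mathcal B_{2c-1}\oplus\mathcal B_{2c}\to\cL$ are therefore good at all the visible points. By Theorem \ref{thgood}, their sum has a free zero over $E$. Its image in $E^N$ is a zero of $f$ at which the differential of $f$ does not vanish, so it is nontrivial.
\end{proof}

\section{Applications}\label{secappl}

\subsection{Finitely generated extensions}

\begin{cor}\label{corfg}
Theorem \ref{intromain} holds for the finitely generated extensions $F$ of $\cM(S)$ of transcendence degree $m$, with $N$ depending only on $n+m$, $d$ and $r$.
\end{cor}

\begin{proof}
The order of vanishing along $S\times\{0\}$ is a valuation of $\cM(S\times\C^{m+1})$ with residue field $\cM(S)(t_1,\dots,t_m)$. The field $F$ is a finite extension of the latter. It is thus the residue field of a valuation of a finite extension of $\cM(S\times\C^{m+1})$, to which Theorem \ref{thmain} applies. Lift the forms, choose a common zero with integral coordinates not all in the maximal ideal, and reduce it.
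\end{proof}

\subsection{The period-index problem}

The next lemma is a variant of Matzri's argument \cite{Matzri}, which only uses diagonal forms.

\begin{lem}\label{lemMatzri}
Let $F$ be a field containing $\C$ and let $m\geq 2$. Assume that all diagonal forms of degree $m$ in $N$ variables over $F$ have a nontrivial zero. Then every element of $K_2(F)/m$ is a sum of fewer than $N$ symbols.
\end{lem}

\begin{proof}
Write the element as $\sum_{i=1}^t\{a_i,b_i\}$ with $t$ minimal, and let $\alpha_i$ be the sum of the first $i$ terms. Set $f_0:=x_0^m$ and $f_i:=a_if_{i-1}+b_ix_i^m$. Let $c$ be the value of $f_i$ at a nonzero vector, with $i\geq 1$. We show by induction that $c\neq 0$, and that $\alpha_i$ is the sum of $i-1$ symbols and of a symbol $\{c,z\}$. It follows that $f_t$ has no nontrivial zero, and hence that $t+1<N$.

Write $c=a_iu+b_ix_i^m$, where $u$ is the value of $f_{i-1}$. If $x_0=\dots=x_{i-1}=0$, then $c\neq 0$ and $\{a_i,b_i\}=\{c,a_i^{-1}\}$. Otherwise $u\neq 0$, and $\alpha_i$ is the sum of $i-1$ symbols and of $\{a_iu,b_i\}$. For $i=1$, this holds because $u$ is an $m$-th power. For $i>1$, it follows from the induction hypothesis and from
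\[\{u,z\}+\{a_i,b_i\}=\{u,z/b_i\}+\{a_iu,b_i\}.\]
If $x_i=0$, we are done. If not, $\{a_iu,b_i\}=\{a_iu,b_ix_i^m\}$. This symbol would vanish if $c$ were zero, contradicting the minimality of $t$. So $c\neq 0$, and the symbol is equal to $\{c,-b_ix_i^m/(a_iu)\}$.
\end{proof}

\begin{thm}\label{thpi}
For all $n\geq 1$ and $m\geq 2$, there is an integer $e(n,m)$ such that the following holds for all irreducible Stein spaces $S$ of dimension $\leq n$.
\begin{enumerate}[(i)]
\item Every $m$-torsion class in $\Br(\cM(S))$ is a sum of at most $e(n,m)$ classes of cyclic algebras of degree $m$.
\item If $p$ is prime and $\eta\in\Br(\cM(S))$ is $p$-primary, then $\ind(\eta)\mid\per(\eta)^{e(n,p)}$.
\end{enumerate}
\end{thm}

\begin{proof}
By the Merkurjev--Suslin theorem \cite{MS}, $K_2(F)/m\simeq\Br(F)[m]$ for all fields $F$ containing $\C$, with symbols corresponding to cyclic algebras. So (i) follows from Theorem \ref{thmain} and Lemma \ref{lemMatzri}.

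Let $\eta$ have period $p^s$ with $s\geq 1$. By (i), the class $p^{s-1}\eta$ is split by an extension of degree dividing $p^{e(n,p)}$. This extension is the field of meromorphic functions of an irreducible Stein space of dimension $\leq n$, and the period of $\eta$ over it divides $p^{s-1}$. Assertion (ii) follows by induction on $s$.
\end{proof}

\subsection{Cohomological dimension}

We record a last formal consequence.

\begin{cor}\label{corcd}
The $p$-cohomological dimension of $\cM(S)$ is bounded in terms of $p$ and of the dimension of the irreducible Stein space $S$.
\end{cor}

\begin{proof}
Krashen and Matzri \cite[Example 1.5 and Proposition 1.9]{KM} attach to a symbol of length $k$ a form of degree $p$ in $2^{k-1}p$ variables. The symbol vanishes modulo $p$ if this form has a nontrivial zero. By Theorem \ref{thmain}, there is thus an integer $k$, depending only on $p$ and $\dim S$, such that $K_k^M(F)/p=0$ for all finite extensions $F$ of $\cM(S)$. The norm residue isomorphism \cite{Voevodsky} gives $H^k(F,\Z/p)=0$ for all these fields. Hence the $p$-cohomological dimension is less than $k$ \cite[I, \S\S3.3 and 4.1]{Serre}.
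\end{proof}

\end{document}
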